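\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\hC}{\widehat{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\Bun}{\mathrm{Bun}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ks}{ks}
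\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Codim}{Codim}

\begin{document}

\title{Moduli spaces of bundles as Calabi--Yau pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simple and simply connected group, and let $\sM_{G,\omega}$ be a moduli space of semistable $G$-bundles on a complex curve, possibly parabolic, parahoric or twisted. We prove three results. (1) If a regularly stable bundle exists, the resultant of the Hitchin map defines a boundary $W$, the wobbly divisor, such that $(\sM_{G,\omega},W)$ is a klt Calabi--Yau pair. (2) All these spaces, including the twisted ones, are of Fano type, and the section rings of their moduli stacks are finitely generated. (3) For ordinary $G$-bundles, the degenerations given by conformal blocks are log canonical Calabi--Yau pairs, whose Hodge line bundle is an explicit ample class on $\overline{\sM}_g$.
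\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a normal complex projective variety and $\Delta$ an effective $\QQ$-divisor. We call $(X,\Delta)$ a klt (resp. log canonical) \emph{Calabi--Yau pair} if $K_X+\Delta\sim_\QQ0$ and the pair is klt (resp. log canonical). A variety of Fano type has many such boundaries, obtained from Bertini's theorem. We show that a moduli space of bundles has a distinguished one, with a modular meaning.

Let $G$ be a simple and simply connected complex group. Let a finite group $A$ act faithfully on a smooth connected projective curve $\hC$, and act on $G$ by automorphisms. Write $g$ for the genus of $C=\hC/A$. We use $\omega$ to denote these actions together with a connected component $\Bun_{G,\omega}$ of the stack of $A$-equivariant $G$-bundles on $\hC$. Let $\sM_{G,\omega}$ be the moduli space of its semistable objects. When $A$ acts trivially on $G$, one obtains the moduli spaces of principal, parabolic and parahoric bundles on $C$, and the spaces $\mathcal{SU}_C(r,L)$ of vector bundles with fixed determinant (see \cite{BS}). Outer actions give the twisted moduli spaces of \cite{He,Da,HK}.

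A bundle is \emph{very stable} if it has no nonzero nilpotent Higgs field, and \emph{wobbly} otherwise. The components of the Hitchin map are homogeneous polynomials on the cotangent spaces of $\sM_{G,\omega}$, so their resultant is a pluri-anticanonical section. Let $W$ be its divisor, scaled so that $W\sim_\QQ-K_{\sM_{G,\omega}}$. The main result is

\begin{thm}[=Theorem \ref{thm CY}]\label{intro CY}
Assume that there is a regularly stable bundle, which is always the case when $g\geq2$. Then $(\sM_{G,\omega},W)$ is a klt Calabi--Yau pair. A regularly stable bundle lies in $\mathrm{Supp}\,W$ if and only if it is wobbly.
\end{thm}

Very stable bundles exist by the theorems of Laumon, Faltings and Ginzburg on the nilpotent cone (see \cite{La,Fa,Gi}). Their relation to the finiteness of the Hitchin map, which underlies the use of a resultant, is also known (see \cite{PN,HH}). The wobbly locus is the ramification locus in the approach of Donagi and Pantev to the geometric Langlands correspondence \cite{DP}, and Pal and Pauly described its components in rank two \cite{PP}. What is new in Theorem \ref{intro CY} is the control of its singularities along every divisor over the moduli space.

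The proof does not use a description of these singularities. We observe that a rational $1$-form has no pole along a divisor if the characteristic polynomial of the corresponding Higgs field has none. An elementary inequality between resultants turns this into the positivity of log discrepancies.

As a consequence, the very stable locus carries a canonical volume form of finite mass and a Ricci-flat K\"ahler metric. When $\sM_{G,\omega}$ is Fano, the pair $(\sM_{G,\omega},tW)$ is K\"ahler--Einstein for all $t$ close to $1$ (see Corollary \ref{cor KE}). We do not reach $t=0$. For $\mathcal{SU}_C(r,L)$ that case is \cite[Problem 9(1)]{XZ}, which Cheltsov and Ross solved in rank two and odd degree \cite{CR}.

Theorem \ref{intro CY} also leads to the second result, which requires no assumption on the genus or on $\omega$.

\begin{thm}[=Theorem \ref{thm fg}]\label{intro fg}
For any line bundles $\sL_1,\dots,\sL_s$ on $\Bun_{G,\omega}$, the algebra
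$$\bigoplus_{m\in\mathbb{Z}^s}H^0(\Bun_{G,\omega},\sL_1^{m_1}\otimes\cdots\otimes\sL_s^{m_s})$$
is finitely generated. If $\sM_{G,\omega}$ is nonempty, it is of Fano type.
\end{thm}

For parabolic bundles, these section rings include the algebra of conformal blocks. Its finite generation was proved by Belkale and Gibney \cite{BG} for $\mathrm{SL}_r$ without marked points, by Moon and Yoo \cite{MY} for $\mathrm{SL}_r$, and by Zhang and Zhou \cite{ZZ} for the classical groups. We follow \cite{MY,ZZ} in adding marked points and applying \cite{BCHM} to an auxiliary Fano moduli space. For the relation between these sections and twisted conformal blocks, see \cite{HK}.

Finally, let $\sC\to B$ be a family of stable curves of genus $g\geq2$ over a smooth connected curve, with smooth general fibre. The algebra of conformal blocks defines a flat family $f:\MM\to B$ whose general fibre is the moduli space of $G$-bundles (compare \cite[Corollary 1.3]{ZZ}). Let $d_1,\dots,d_l$ be the degrees of the basic invariants of $\fg=\mathrm{Lie}(G)$, and let $\lambda_d$ be the determinant of the direct image of $K_{\sC/B}^{d}$.

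\begin{thm}[=Theorem \ref{thm family}]\label{intro family}
The wobbly divisors of the smooth curves extend to an effective $\QQ$-divisor $\WW$ on $\MM$ such that
\begin{itemize}
\item[(1)] every fibre $(\MM_b,\WW|_{\MM_b})$ is a log canonical Calabi--Yau pair;
\item[(2)] $K_{\MM/B}+\WW\sim_\QQ f^*\big(\sum_{i=1}^l\frac1{d_i}\lambda_{d_i}\big)$.
\end{itemize}
The class $\sum\frac1{d_i}\lambda_{d_i}$ is ample on $\overline{\sM}_g$.
\end{thm}

The article is organized as follows. Section 2 contains the preliminaries on moduli spaces, codimension estimates, Hitchin Hamiltonians and resultants. Section 3 computes the anti-canonical bundle. Theorems \ref{intro CY}, \ref{intro fg} and \ref{intro family} are proved in Sections 4, 5 and 6 respectively.

\section{Preliminaries}

\subsection{Moduli spaces of equivariant $G$-bundles}

An $(A,G)$-bundle is a $G$-bundle $E$ on $\hC$ with a lift of the action of $A$ such that $a(eh)=a(e)a(h)$ for $e\in E$ and $h\in G$. Its deformations are governed by $R\Gamma(\hC,\ad E)^A$. Hence $\Bun_{G,\omega}$ is smooth and irreducible. We call $E$ semistable if its underlying $G$-bundle is semistable. Let
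$$\sD:=\det R\Gamma(\hC,\ad\mathcal{E})^{-1},$$
where $\mathcal{E}$ is the universal bundle. The following is standard, and we recall the construction to fix notation.

\begin{prop}\label{prop moduli}
If $\Bun^{ss}_{G,\omega}$ is nonempty, it has a good moduli space $\sM_{G,\omega}$. This is a normal projective variety, on which a power of $\sD$ descends to an ample line bundle.
\end{prop}

\begin{proof}
For $A=1$ see \cite{Fa,Ku}; call the resulting space $\sM_G(\hC)$. In general, fix a faithful representation $V$ of $G\rtimes A$ and a sufficiently ample $A$-linearized line bundle $\sO(1)$ on $\hC$. Let $\mathcal{R}$ parametrize semistable $G$-bundles $E$ with a basis of $H^0(E(V)(1))$. It is smooth, and $\sM_G(\hC)$ is its good quotient by a group $\mathrm{GL}_N$. The group $A$ acts on $\mathcal{R}$ and commutes with $\mathrm{GL}_N$.

For $E\in\Bun^{ss}_{G,\omega}$, the representation $\tau$ of $A$ on $H^0(E(V)(1))$ is independent of $E$. Let $A_\tau\subset\mathrm{GL}_N\times A$ be its graph and $Z_\tau\subset\mathrm{GL}_N$ its centralizer. The objects parametrized by $\mathcal{R}$ have no automorphisms. Thus $\Bun^{ss}_{G,\omega}=[S/Z_\tau]$ for a component $S$ of the smooth fixed locus $\mathcal{R}^{A_\tau}$.

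By Luna's theorem \cite{Lu}, if $H\subset H'$ are reductive groups acting on an affine variety $X$, then $X^H/\!/N_{H'}(H)\to X/\!/H'$ is finite. Apply this over affine open subsets of $\sM_G(\hC)/A$. Since $Z_\tau$ has finite index in the normalizer of $A_\tau$, the normal variety $S/\!/Z_\tau$ is finite over $\sM_G(\hC)$.
\end{proof}

A semistable $E$ is \emph{stable} if its orbit in $S$ is closed and $\mathrm{Aut}(E)$ is finite. It is \emph{regularly stable} if moreover $\mathrm{Aut}(E)=Z(G)^A$. By the slice theorem, the regularly stable locus $\Bun^{rs}_{G,\omega}$ is the preimage of a smooth open subset $\sM^{rs}_{G,\omega}\subset\sM_{G,\omega}$, and it is a $Z(G)^A$-gerbe over that subset.

Let $\pi:\hC\to C$ be the quotient map. For $x\in C$, choose $\hat x\in\pi^{-1}(x)$, let $N_x$ be the order of its stabilizer, and choose a coordinate $w$ at $\hat x$ such that $z=w^{N_x}$ is a coordinate at $x$. For an $A$-equivariant vector bundle $F$ and $u\in[0,1)\cap\frac1{N_x}\mathbb{Z}$, let $F_{x,u}\subset F|_{\hat x}$ be the eigenspace such that $z^uF_{x,u}$ is invariant. Near $\hat x$, the map $\pi^*\pi^A_*F\to F$ is the inclusion
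\begin{equation}\label{eq local}
\bigoplus_uz^uF_{x,u}[[w]]\subset\bigoplus_uF_{x,u}[[w]].
\end{equation}
Riemann--Roch on $C$ therefore gives
\begin{equation}\label{eq RR}
\dim H^1(\hC,F)^A\geq(g-1)\,\mathrm{rk}\,F-\frac{\deg F}{|A|}+\sum_{x,u}u\dim F_{x,u}.
\end{equation}

The isomorphism class of $E|_{\hat x}$ with the action of the stabilizer is constant on $\Bun_{G,\omega}$. We write $\fg_{x,u}$ for $(\ad E)_{x,u}$, and $L_x$ for the group of equivariant automorphisms of $E|_{\hat x}$. This is the fixed group of an automorphism of $G$ of finite order. It is thus connected and reductive \cite{St}, with Lie algebra $\fg_{x,0}$.

\subsection{Codimension estimates}

\begin{prop}\label{prop codim}
Let $m\geq1$, and let $J\subset C$ be a finite, possibly empty, set. Assume that for $x\in J$, $\fg_{x,0}$ is a Cartan subalgebra of $\fg$ and $\fg_{x,u}=0$ for $0<u<1/m$. Then
$$\Codim(\Bun_{G,\omega}\setminus\Bun^{rs}_{G,\omega})\geq g-1+|J|/m.$$
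\end{prop}

\begin{proof}
We may assume that the right side is positive. Let $E$ be a very general point of a component $Y$ of the complement. We first find an $A$-invariant subbundle $\mathfrak{q}\subsetneq\ad E$ with $\deg\mathfrak{q}\geq0$ such that the deformations of $E$ along $Y$ come from $H^1(\mathfrak{q})^A$.

Suppose that $E$ is not stable. If it is not semistable, take the parabolic subalgebra bundle of its canonical reduction, which is invariant by uniqueness. If it is semistable, the Hilbert--Mumford criterion gives a nontrivial one-parameter degeneration to a semistable bundle, and hence an invariant parabolic subalgebra bundle of degree $0$. Reductions form countably many algebraic families. By generic smoothness, we may thus choose $\mathfrak{q}$ so that it deforms with $E$ along $Y$.

If $E$ is stable, it has a noncentral automorphism $s$ of finite order which deforms along $Y$. Take $\mathfrak{q}=(\ad E)^s$. This is a direct summand of $\ad E$, so it has degree $0$.

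For $x\in J$, a generator of the stabilizer acts on $\fg$ as $\mathrm{Ad}(t)$, where $t$ is regular in the maximal torus $L_x$. A parabolic subalgebra preserved by $\mathrm{Ad}(t)$ contains $\fg_{x,0}$. So does the fixed subalgebra of $s(\hat x)\in L_x$. Hence $F=\ad E/\mathfrak{q}$ satisfies $F_{x,0}=0$ for $x\in J$. By \eqref{eq RR},
$$\Codim Y\geq\dim H^1(F)^A\geq(g-1+|J|/m)\,\mathrm{rk}\,F.\qedhere$$
\end{proof}

\subsection{Hitchin Hamiltonians}\label{subsection Hitchin}

Write $M=\sM_{G,\omega}$ and $n=\dim M$, and assume $M^{rs}\neq\emptyset$. A Higgs field on $E$ is an element of $H^0(\ad E\otimes K_{\hC})^A$. The Killing form and Serre duality give a pairing $\langle\,,\rangle$ of Higgs fields with $H^1(\ad E)^A$.

Let $q:S\to M$ be the quotient map, and let $\xi$ be a $1$-form on an open subset $U$ of the smooth locus $M^{reg}$. The Kodaira--Spencer map
$$\ks:T_S\to(R^1pr_{S*}\ad\mathcal{E})^A$$
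is surjective, and its kernel is generated by $\mathrm{Lie}(Z_\tau)$. Since $q^*\xi$ vanishes on this kernel, there is a unique family $\phi_\xi$ of Higgs fields over $q^{-1}(U)$ such that
\begin{equation}\label{eq pairing}
q^*\xi(\partial)=\langle\phi_\xi,\ks(\partial)\rangle
\end{equation}
for all vector fields $\partial$. Over $M^{rs}$, this identifies cotangent vectors with Higgs fields.

Let $P\in\CC[\fg]^G$ be homogeneous of degree $d$, and let $\ell\in H^0(K_{\hC}^d)^\vee$. Then $\ell(P(\phi_\xi))$ is a form of degree $d$ in $\xi$, whose coefficients are $Z_\tau$-invariant regular functions. It therefore defines a section of $\Sym^dT_M$ on the whole of $M^{reg}$. Let
$$\sH\subset\bigoplus_{d\geq0}H^0(M^{reg},\Sym^dT_M)$$
be the finitely generated graded algebra spanned by products of these \emph{Hitchin Hamiltonians}. We need one half of Hitchin's integrability theorem \cite{Hi}, in the equivariant setting.

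\begin{lem}\label{lem dimension}
The Krull dimension of $\sH$ is at most $n$.
\end{lem}

\begin{proof}
Let $r$ be the rank of the differential of the Hitchin map at $(E,\phi)\in T^*M^{rs}$. It suffices to show $r\leq n$. The tangent space at this point has dimension $2n$ and equals
$$\mathbb{H}=\mathbb{H}^1\big(\ad E\xrightarrow{[\phi,\,\cdot\,]}\ad E\otimes K_{\hC}\big)^A$$
(see \cite{BR}). Let $\fz$ be the kernel of $[\phi,\cdot\,]$. The edge map $H^1(\fz)^A\to\mathbb{H}$ is injective. Its image consists of deformations that locally leave $\phi$ unchanged. Thus $\dim H^1(\fz)^A\leq2n-r$.

The variation of $P(\phi)$ is the Killing product of $\dot\phi$ with the gradient $\nabla P(\phi)$, and this gradient commutes with $\phi$. So the differential factors through the restriction map $\mathbb{H}\to H^0(\fz^\vee\otimes K_{\hC})^A$. By Serre duality, $r\leq\dim H^1(\fz)^A$.
\end{proof}

\subsection{Resultants}

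For forms $F_1,\dots,F_n$ in $n$ variables, of degrees $e_1,\dots,e_n$, the resultant $\Res(F)$ vanishes exactly when the $F_i$ have a common nonzero root. Put $D=\prod e_i$. We use the following properties (see \cite[Chapter 13]{GKZ}).
\begin{itemize}
\item[(R1)] The resultant is multiplicative in each $F_i$, and $\Res(\xi_1,\dots,\xi_n)=1$.
\item[(R2)] A linear substitution $h$ of the variables multiplies it by $(\det h)^D$.
\item[(R3)] Applying a matrix $c$ to some of the forms, all of the same degree $e$, multiplies it by $(\det c)^{D/e}$.
\end{itemize}
The next lemma reflects the relation between resultants and transfinite diameters found by DeMarco and Rumely \cite{DR}. We give a direct proof.

\begin{lem}\label{lem resultant}
Let $k\supset\CC$ be an algebraically closed field with a non-archimedean absolute value that is trivial on $\CC$. Let $F_1,\dots,F_n$ and $Q_1,\dots,Q_n$ be forms of degree $d$ on $k^n$, with $\Res(Q)\neq0$. Assume that
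$$|Q_j(\xi)|\leq\max_i|F_i(\xi)|\qquad\text{for all $j$ and all $\xi\neq0$}.$$
Then $|\Res(Q)|\leq|\Res(F)|$. If the hypothesis is a strict inequality for $j=1$ and all $\xi\neq0$, the conclusion is strict.
\end{lem}

\begin{proof}
The common zeros of $Q_2,\dots,Q_n$ in $\mathbb{P}^{n-1}$ form a nonempty set disjoint from $\{Q_1=0\}$. This set is therefore finite; let $p_1,\dots,p_s$ represent its points. As a polynomial in a form $Q$ of degree $d$, the resultant $\Res(Q,Q_2,\dots,Q_n)$ vanishes exactly on the hyperplanes $Q(p_a)=0$. Hence
$$\Res(Q,Q_2,\dots,Q_n)=\gamma\prod_aQ(p_a)^{m_a},\qquad\gamma\neq0,\quad m_a>0.$$
For each $a$, the vectors $c\in\CC^n$ with $|\sum c_iF_i(p_a)|<\max_i|F_i(p_a)|$ form a proper linear subspace. Choose $c$ outside these subspaces and replace $Q_1$ by $\sum c_iF_i$. The absolute value of the resultant does not decrease, and it increases under the strict hypothesis.

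In particular the new resultant is nonzero, so we can replace $Q_2,\dots,Q_n$ in turn in the same way. We obtain a complex matrix $c$ with $|\Res(Q)|\leq|\Res(cF)|$, strictly under the strict hypothesis. Finally, $|\Res(cF)|\leq|\Res(F)|$ by (R3).
\end{proof}

\section{Anti-canonical bundles of moduli spaces}

This section is needed only for Sections 5 and 6. We show that every stack $\Bun_{G,\omega}$ is dominated by one whose natural polarization is anti-canonical. This extends the canonical parabolic data used in \cite{MY,ZZ}.

\begin{lem}\label{lem canonical}
Let $\sV=\ad\mathcal{E}$. In $\mathrm{Pic}(\Bun_{G,\omega})\otimes\QQ$, we have
$$-K_{\Bun_{G,\omega}}=\frac1{|A|}\sD+\sum_{x,u}u\,\det\sV_{x,u}.$$
\end{lem}

\begin{proof}
Let $\sV'=\pi_*^A\sV$, so that $K_{\Bun_{G,\omega}}=\det R\Gamma(C,\sV')$. By \eqref{eq local},
$$-\sD=\det R\Gamma(C,\sV'\otimes\pi_*\sO_{\hC})+|A|\sum_{x,u}u\,\det\sV_{x,u}.$$
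In the Grothendieck group of $C$, the class $[\pi_*\sO_{\hC}]-|A|[\sO_C]$ is a combination of points $y$ outside the branch locus. For such $y$, the line bundle $\det\sV'|_y$ is trivial, because $G$ has no nontrivial characters. So the first term on the right is $|A|K_{\Bun_{G,\omega}}$.
\end{proof}

\begin{defn}
The data $\omega$ is \emph{canonical} if, for every $x$, the rational character $\sum_uu\det\fg_{x,u}$ of $L_x$ is zero.
\end{defn}

For canonical data, Lemma \ref{lem canonical} reads $-K_{\Bun_{G,\omega}}=\sD/|A|$.

\begin{prop}\label{prop cover}
For any $\omega$, there are canonical data $\omega_c$ with
$$\Codim(\Bun_{G,\omega_c}\setminus\Bun^{rs}_{G,\omega_c})\geq2$$
and a smooth projective morphism $\Bun_{G,\omega_c}\to\Bun_{G,\omega}$ whose fibres are products of flag varieties.
\end{prop}

\begin{proof}
The argument has two steps.

{\bf Step I}: the local choice. Fix $x\in C$ and a maximal torus $T_x\subset L_x$. Let $\fg_{u,\beta}\subset\fg_{x,u}$ be the weight spaces of $T_x$. Consider the affine functions
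$$\beta+u+j\qquad(\fg_{u,\beta}\neq0,\ \beta\neq0,\ j\in\mathbb{Z})$$
on $X_*(T_x)_{\mathbb{R}}$. They are the real roots of the twisted loop algebra at $x$ (see \cite[Chapter 8]{Ka}). The affine Weyl group permutes them, preserves their multiplicities, and acts transitively on the alcoves.

Let $\{\cdot\}$ denote the fractional part, put $b(y)=\{y\}(1-\{y\})$, and set
$$\Psi(\vartheta)=\sum_{u,\ \beta\neq0}\dim\fg_{u,\beta}\cdot b(\beta(\vartheta)+u).$$
This function is continuous, periodic and invariant under the affine Weyl group. The derivative of $b$ jumps upwards at the integers, so the maximum of $\Psi$ is not attained on a wall. It is thus attained at an interior point $\vartheta_x$ of an alcove whose closure contains $0$. On this alcove $\Psi$ is a strictly concave quadratic polynomial with rational coefficients, so $\vartheta_x$ is rational. Since $\sum\dim\fg_{u,\beta}\cdot\beta=0$, the equation $d\Psi(\vartheta_x)=0$ becomes
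\begin{equation}\label{eq balanced}
\sum_{u,\beta}\dim\fg_{u,\beta}\cdot\{\beta(\vartheta_x)+u\}\,\beta=0.
\end{equation}

{\bf Step II}: the modification. Outside the branch locus we have $L_x=G$, and we can use the same $\vartheta$ at every point. Choose $m$ such that $m\vartheta$ is integral. Let $J$ consist of $3m$ such points, and let $I$ be the union of $J$ and the branch locus.

Take a Galois cover $\hC'\to C$ dominating $\hC$, with sufficiently divisible ramification indices over $I$. Its group $A'$ acts on $G$ through $A$. Pull back a fixed $E_0\in\Bun_{G,\omega}$ to $\hC'$. Reglue it equivariantly over each $x\in I$ by the loop $z^{-\vartheta_x}$. This gives an $(A',G)$-bundle $E_0'$; let $\omega_c$ be the data of its component.

A vector $e\in\fg_{u,\beta}$ gives the basis vector $e'=z^{-\beta(\vartheta_x)}e$ of $\ad E_0'$, and the invariant section $z^ue$ equals $z^{\beta(\vartheta_x)+u}e'$. Thus $e'$ lies in the eigenspace with index $\{\beta(\vartheta_x)+u\}$, and the new group $L_x$ is $T_x$. At points outside $I$ the stabilizers act trivially. So $\omega_c$ is canonical by \eqref{eq balanced}, and Proposition \ref{prop codim} gives the codimension estimate.

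By \cite{BS,Da}, the functor $E\mapsto\pi_*^A\mathrm{Isom}(E_0,E)$ identifies the bundles of the same local type as $E_0$ with the torsors under the smooth group scheme $\sG=\pi_*^A\mathrm{Aut}(E_0)$. Define $\sG'$ in the same way from $E_0'$. It agrees with $\sG$ outside $I$. At $x\in I$, the groups $\sG(\widehat\sO_x)$ and $\sG'(\widehat\sO_x)$ are the parahoric subgroups of the points $0$ and $\vartheta_x$. By the choice of the alcove, the second is the preimage in the first of a Borel subgroup $B_x\subset L_x$. Extension of structure group is the required morphism, with fibre $\prod_{x\in I}L_x/B_x$.
\end{proof}

\section{The Calabi--Yau structure of moduli spaces}

We keep the notation of Section \ref{subsection Hitchin} and assume $n>0$. By Lemma \ref{lem dimension} and Noether normalization, there are $F_1,\dots,F_n\in\sH$, homogeneous of a common degree $d>0$, such that $\sH$ is integral over $\CC[F_1,\dots,F_n]$. By (R2),
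$$\Res(F)\in H^0(M^{reg},(\det T_M)^{d^n}).$$
The aim of this section is to prove

\begin{thm}\label{thm CY}
Let $M=\sM_{G,\omega}$, and assume $M^{rs}\neq\emptyset$. Then $\Res(F)\neq0$, and the effective $\QQ$-divisor
$$W:=d^{-n}\,\mathrm{div}(\Res(F))$$
does not depend on the choice of the $F_i$. The pair $(M,W)$ is a klt Calabi--Yau pair, and $M^{rs}\cap\mathrm{Supp}\,W$ is the set of wobbly bundles in $M^{rs}$.
\end{thm}

The assumption holds for $g\geq2$ by Proposition \ref{prop codim}.

We state the key lemma in a form that also applies to degenerating curves. Let $R\supset\CC$ be a discrete valuation ring. Let $Y\to\mathrm{Spec}\,R$ be a projective semistable curve, with $Y$ regular and with smooth generic fibre. Let $\partial$ be a $\CC$-derivation of $R$, together with a lift to $\sO_Y$. A vector bundle $\sV$ with transition matrices $g_{ab}$ has a Kodaira--Spencer class $\ks(\partial)\in H^1(\mathcal{E}nd\,\sV)$, represented by the cocycle $\partial(g_{ab})g_{ab}^{-1}$.

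\begin{lem}\label{lem key}
Let $\sV$ be a vector bundle on the generic fibre of $Y$, and let $\psi:\sV\to\sV\otimes K_{Y/R}$ be a homomorphism. Assume that the coefficients of the characteristic polynomial of $\psi$ extend to sections of $K_{Y/R}^j$ on $Y$. Then the Serre duality pairing $\int\mathrm{tr}(\psi\cdot\ks(\partial))$ belongs to $R$.
\end{lem}

\begin{proof}
We extend $(\sV,\psi)$ as in the proof of properness of the Hitchin map (see \cite{Ni,Fa}); no semistability is needed. Choose a torsion-free coherent extension $\sV_0$ of $\sV$ to $Y$, and put
$$\sV_1=\sum_{0\leq j<\mathrm{rk}\,\sV}\psi^j(\sV_0\otimes K_{Y/R}^{-j}).$$
By the Cayley--Hamilton theorem, $\psi(\sV_1\otimes K_{Y/R}^{-1})\subset\sV_1$. Hence $\psi$ extends to $\sV_1^{\vee\vee}$, which is locally free because $Y$ is a regular surface. Computing $\ks(\partial)$ with this bundle, we see that $\mathrm{tr}(\psi\cdot\ks(\partial))$ comes from $H^1(Y,K_{Y/R})=R$.
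\end{proof}

\begin{proof}[Proof of Theorem \ref{thm CY}]
Let $\Gamma$ be a prime divisor on a smooth birational model $M'$ of $M$. Choose local coordinates $y,x_2,\dots,x_n$ at a general point of $\Gamma=\{y=0\}$. Let $\KK=\CC(M)$, and extend the absolute value $e^{-\ord_\Gamma}$ to an algebraic closure $\overline\KK$. Write $1$-forms as
$$\xi=\xi_1\frac{dy}y+\xi_2\,dx_2+\dots+\xi_n\,dx_n,\qquad\xi_j\in\overline\KK.$$
The $F_i$ become forms in $\xi_1,\dots,\xi_n$ with coefficients in $\KK$.

{\bf Step I}: We show that
\begin{equation}\label{eq ball}
\max_i|F_i(\xi)|\leq1\quad\Longrightarrow\quad|\xi_1|<1\ \text{ and }\ |\xi_j|\leq1\ \ (j\geq2).
\end{equation}
Choose a finite extension $\KK'$ of $\KK$ which contains the $\xi_j$, and over which the generic point of $M$ is represented by a bundle $E$. Its valuation ring $R$ is the local ring of a prime divisor $\Gamma'$ on the normalization of $M'$ in $\KK'$.

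The form $\xi\in\Omega_{\KK'/\CC}$ corresponds to a Higgs field $\phi$ on $E$. Since $\sH$ is integral over $\CC[F]$, all Hamiltonians take values in $R$ at $\xi$. In particular, the coefficients of the characteristic polynomial of $\psi=\ad\phi$ lie in $H^0(K_{\hC}^j)\otimes R$.

Let $\partial$ be any $\CC$-derivation of $R$. It lifts to $Y=\hC\times\mathrm{Spec}\,R$. The Kodaira--Spencer class of the vector bundle $\ad E$ is the image of that of $E$ under $\ad$. By \eqref{eq pairing} and Lemma \ref{lem key},
$$\xi(\partial)=\int\mathrm{tr}\big(\ad\phi\cdot\ad\ks(\partial)\big)\in R.$$
Thus $\xi$ has no pole along $\Gamma'$.

In characteristic zero, $dy/y,dx_2,\dots,dx_n$ is still a basis of the logarithmic $1$-forms at the generic point of $\Gamma'$. So all $\xi_j$ lie in $R$. The residue of $\xi$ is $e\,\xi_1|_{\Gamma'}$, where $e$ is the ramification index, and this residue vanishes. This proves \eqref{eq ball}.

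{\bf Step II}: We compare resultants. Applying \eqref{eq ball} to all multiples of $\xi$ shows that the $F_i$ have no common nonzero root. After rescaling $\xi\neq0$ so that $\max_i|F_i(\xi)|=1$, it also gives
$$|\xi_1^d|<\max_i|F_i(\xi)|,\qquad|\xi_j^d|\leq\max_i|F_i(\xi)|.$$
Write
$$\Res(F)=\rho\cdot(y\partial_y\wedge\partial_{x_2}\wedge\dots\wedge\partial_{x_n})^{d^n},\qquad\rho\in\KK.$$
Lemma \ref{lem resultant} with $Q_j=\xi_j^d$ gives $|\rho|>1$. So $\Res(F)\neq0$, and as a rational section of $-d^nK_{M'}$ it satisfies
\begin{equation}\label{eq discrepancy}
\ord_\Gamma\Res(F)=d^n+\ord_\Gamma\rho<d^n.
\end{equation}

The pluricanonical form $\Res(F)^{-1}$ trivializes $d^n(K_M+W)$. The coefficient of $\Gamma$ in the crepant pullback of $W$ is therefore $d^{-n}\ord_\Gamma\Res(F)$, which is less than $1$ by \eqref{eq discrepancy}. As $\Gamma$ was arbitrary, $(M,W)$ is a klt Calabi--Yau pair.

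{\bf Step III}: Let $F'$ be another choice. By (R1), replacing the forms by a common power does not change $W$, so we may assume that $F$ and $F'$ have the same degree. Each is integral over the other. Hence $\max_i|F_i(\xi)|=\max_i|F_i'(\xi)|$ for every $\Gamma$ and $\xi$. By Lemma \ref{lem resultant}, the two resultants have the same order along every divisor.

Finally, $\Res(F)$ vanishes at $E\in M^{rs}$ exactly when some Higgs field $\phi\neq0$ is a common zero of the $F_i$. By integrality, this means that all Hamiltonians of positive degree vanish at $\phi$, that is, $\phi$ is nilpotent.
\end{proof}

\begin{ex}
For $G=\mathrm{SL}_2$ and $C=\mathbb{P}^1$ with four parabolic points, $M=\mathbb{P}^1$. In a suitable coordinate, the Hamiltonian is $z(z-1)(z-a)\partial_z^2$. Thus $W=\frac12([0]+[1]+[a]+[\infty])$, and $(M,W)$ is the quotient of an elliptic curve by $\pm1$.
\end{ex}

\begin{cor}\label{cor KE}
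Under the assumption of Theorem \ref{thm CY}, the following hold.
\begin{itemize}
\item[(1)] The volume form $|\Res(F)|^{-2/d^n}$ has finite mass. Every ample class on $M$ contains a unique Ricci-flat K\"ahler current for the pair $(M,W)$, and it is a smooth metric on $M^{reg}\setminus\mathrm{Supp}\,W$.
\item[(2)] If $-K_M$ is ample, there is $\varepsilon>0$ such that $(M,tW)$ has a K\"ahler--Einstein metric for every rational $t$ with $|t-1|<\varepsilon$. Its curvature has the sign of $1-t$.
\end{itemize}
\end{cor}

\begin{proof}
The finiteness of the mass is equivalent to the klt condition. Klt pairs with torsion or ample log canonical class have K\"ahler--Einstein metrics by \cite[Section 7]{EGZ}. This gives (1).

In (2), $W$ is $\QQ$-Cartier, so $(M,(1+c)W)$ is klt for some rational $c>0$. The case $1\leq t\leq1+c$ follows again from \cite{EGZ}. For $0<t<1$, every log discrepancy of $(M,tW)$ is at least $c/(1+c)$ times that of $M$. Since $-(K_M+tW)\sim_\QQ-(1-t)K_M$, Tian's invariant satisfies
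$$\alpha(M,tW)\geq\frac{c\,\alpha(M)}{(1+c)(1-t)}.$$
This exceeds $1$ for $t$ close to $1$, and then the metric exists by Tian's criterion for log Fano pairs \cite{BBEGZ}.
\end{proof}

\section{Fano type and finite generation}

\begin{thm}\label{thm fg}
For any $\omega$ and any line bundles $\sL_1,\dots,\sL_s$ on $\Bun_{G,\omega}$, the algebra
$$\bigoplus_{m\in\mathbb{Z}^s}H^0(\Bun_{G,\omega},\sL_1^{m_1}\otimes\cdots\otimes\sL_s^{m_s})$$
is finitely generated. If $\sM_{G,\omega}$ is nonempty, it is of Fano type.
\end{thm}

We use two standard facts. A klt Fano variety has a small $\QQ$-factorialization, which is of Fano type and is a Mori dream space \cite{BCHM}. In particular, the multi-section ring of any finite set of Weil divisors is finitely generated. Moreover, Fano type is preserved by the steps of any minimal model program and by contractions \cite[Lemma 2.8]{PS}.

\begin{proof}
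Let $p:\Bun_{G,\omega_c}\to\Bun_{G,\omega}$ be as in Proposition \ref{prop cover}, and put $M_c=\sM_{G,\omega_c}$. A prime divisor in $M_c\setminus M_c^{rs}$ would be Cartier at its generic point. Its preimage would then contain a divisor outside $\Bun^{rs}_{G,\omega_c}$, which is impossible. So $M_c\setminus M_c^{rs}$ has codimension at least two.

By Lemma \ref{lem canonical} and Proposition \ref{prop moduli}, $-K_{M_c}$ is an ample $\QQ$-Cartier divisor. By Theorem \ref{thm CY}, $M_c$ is a klt Fano variety.

Pulling back by $p$ and restricting to $\Bun^{rs}_{G,\omega_c}$ does not change the sections of a line bundle. A line bundle on this gerbe with a nonzero section descends to $M_c^{rs}$. The vectors $m$ for which $\bigotimes\sL_i^{m_i}$ descends form a sublattice of $\mathbb{Z}^s$. Our algebra is thus a multi-section ring of Weil divisors on $M_c$, so it is finitely generated.

Now let $\sL$ be a power of $\sD$ that descends to an ample line bundle $L$ on $M=\sM_{G,\omega}$. Let $L_c$ be the divisor class on $M_c$ defined by $p^*\sL$. Let $U\subset M_c^{rs}$ be the open set of bundles with semistable image under $p$. Then
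$$\bigoplus_{m\geq0}H^0(M,L^m)=\bigoplus_{m\geq0}H^0(\Bun^{ss}_{G,\omega},\sL^m)=\bigoplus_{m\geq0}H^0(U,mL_c).$$
Let $\Delta$ be the divisorial part of $M_c\setminus U$. The algebra above has finitely many generators, so it equals the section ring of $L_c+a\Delta$ on $M_c$ for $a\gg0$. Thus $M$ is the ample model of this divisor. It is obtained from a small $\QQ$-factorialization of $M_c$ by a minimal model program followed by a contraction. Hence $M$ is of Fano type.
\end{proof}

The next section needs the following consequence. For classical $\fg$ it is the result of \cite{ZZ}.

\begin{cor}\label{cor nodal}
For any simple $\fg$ and any pointed stable curve $X$, the algebra of conformal blocks $\mathbb{V}^\dagger_{X,\fg}$ is a finitely generated normal domain.
\end{cor}

\begin{proof}
If $X$ is smooth, this algebra is the Cox ring of the stack of $G$-bundles with Borel reductions at the marked points \cite{LS,Ma}. It is finitely generated by Theorem \ref{thm fg}, and it is a normal domain because the stack is smooth and irreducible.

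If $X$ is nodal, factorization gives an increasing multiplicative filtration of $\mathbb{V}^\dagger_{X,\fg}$, indexed by $\mathbb{N}$. The associated graded algebra is the invariant ring of a torus acting on the tensor product of the algebras of the pointed components of the normalization (see \cite[Section 3]{Ma}). This invariant ring is a finitely generated normal domain. These properties pass to the filtered algebra.
\end{proof}

\section{Degeneration to stable curves}

Let $\sC\to B$ be a family of stable curves of genus $g\geq2$ over a smooth connected curve, with smooth general fibre. Let $p:\Bun_G(\sC/B)\to B$ be the stack of $G$-bundles, which is smooth with irreducible fibres. The sheaves $p_*\sD^m$ are locally free and commute with base change. Their fibres are spaces of conformal blocks, compatibly with multiplication (see \cite{TUY}, \cite[Theorem 1.7]{BF} and \cite{BG}). Set
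$$f:\MM:=\mathbf{Proj}_B\bigoplus_{m\geq0}p_*\sD^m\longrightarrow B.$$

Over the smooth curves, this is the relative moduli space of semistable $G$-bundles. At the finitely many remaining points, the algebra is finitely generated by Corollary \ref{cor nodal} and Nakayama's lemma. So $f$ is flat and projective, with normal irreducible fibres of dimension $n=(g-1)\dim G$, and $\MM$ is normal.

\begin{thm}\label{thm family}
There is an effective $\QQ$-divisor $\WW$ on $\MM$, which restricts to $W$ over every smooth curve, such that $(\MM,\WW+\MM_b)$ is log canonical for all $b\in B$. Moreover,
\begin{itemize}
\item[(1)] every fibre $(\MM_b,\WW|_{\MM_b})$ is a log canonical Calabi--Yau pair;
\item[(2)] $K_{\MM/B}+\WW\sim_\QQ f^*\big(\sum_{i=1}^l\frac1{d_i}\lambda_{d_i}\big)$.
\end{itemize}
The class $\sum\frac1{d_i}\lambda_{d_i}$ is ample on $\overline{\sM}_g$.
\end{thm}

\begin{proof}
{\bf Step I}: construction of $\WW$. Let $\mathcal{A}_i$ be the direct image of $K_{\sC/B}^{d_i}$. It is locally free of rank $(2d_i-1)(g-1)$, and these ranks add up to $n$. The basic invariants of $\fg$ define rational sections $H^{(i)}$ of $\Sym^{d_i}T_{\MM/B}\otimes f^*\mathcal{A}_i$ on the smooth locus of $f$. By Section \ref{subsection Hitchin}, they have no horizontal poles.

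They have no pole along a fibre either. Indeed, the rational map $\Bun_G(\sC/B)\dashrightarrow\MM$ sends the generic point of $\Bun_G(\sC_b)$ to that of $\MM_b$. A relative $1$-form $\xi$ that is regular at the latter point pulls back to a regular family of Higgs fields at the former. The rational function $H^{(i)}(\xi)$ thus has a regular pullback, so it has no pole along $\MM_b$.

Trivializing the $\mathcal{A}_i$ locally, we obtain $n$ forms $H_1,\dots,H_n$. Let $D$ be the product of their degrees. By (R2) and (R3), $\Res(H)$ is a global section of
$$(\det T_{\MM/B})^D\otimes f^*\bigotimes_i(\det\mathcal{A}_i)^{D/d_i}.$$
Let $F_j$ be powers of the $H_j$ with a common degree $d$. Then $\Res(F)=\Res(H)^{d^n/D}$, which is nonzero over each smooth curve by Theorem \ref{thm CY}. So $\WW=D^{-1}\mathrm{div}(\Res(H))$ is effective, restricts to $W$ over the smooth curves, and satisfies (2).

{\bf Step II}: log canonicity. Let $t$ be a local parameter at $b\in B$. Let $\Gamma$ be a prime divisor on a smooth model of $\MM$, which either dominates $B$ or lies over $b$. In both cases, $dt/t$ can be completed to a basis $dt/t,\eta_1,\dots,\eta_n$ of the logarithmic $1$-forms at the generic point of $\Gamma$. Let $\partial_1,\dots,\partial_n$ be the members of the dual basis that annihilate $t$.

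Let $\xi=\sum\xi_j\eta_j$ be a relative form over $\overline{\CC(\MM)}$ with $\max_i|F_i(\xi)|\leq1$. We claim that $|\xi_j|\leq1$ for all $j$. Choose $R$, $E$ and $\phi$ as in the proof of Theorem \ref{thm CY}, and let $s$ be a uniformizer of $R$. Each $\partial_j$ extends to an $\sO_B$-linear derivation of $R$ with $\partial_js\in sR$. It therefore acts on $\sC\times_B\mathrm{Spec}\,R$.

The singular points of this surface have local equations $xy=\epsilon s^k$, where $\epsilon$ is a unit and $\partial_jx=\partial_jy=0$. Its minimal resolution $Y$ is obtained by successively blowing up the ideals $(x/s^a,y/s^a,s)$. These ideals are preserved by $\partial_j$, so $\partial_j$ lifts to $Y$. The curve $Y$ is semistable, and $K_{Y/R}$ is the pullback of $K_{\sC/B}$. Hence the characteristic polynomial of $\ad\phi$ extends to $Y$. Lemma \ref{lem key} gives $\xi_j=\xi(\partial_j)\in R$, as claimed.

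Write $\Res(F)=\rho\cdot(\partial_1\wedge\dots\wedge\partial_n)^{d^n}$. By the claim and Lemma \ref{lem resultant}, $|\rho|\geq1$. Near $\MM_b$, the divisor $d^n(K_\MM+\WW+\MM_b)$ is trivialized by
$$\Res(F)^{-1}\otimes(dt/t)^{d^n}=\rho^{-1}(\eta_1\wedge\dots\wedge\eta_n\wedge dt/t)^{d^n}.$$
This form has a pole of order at most $d^n$ along $\Gamma$. Since $b$ and $\Gamma$ were arbitrary, $(\MM,\WW+\MM_b)$ is log canonical for every $b$.

{\bf Step III}: By Step II, $\WW$ contains no fibre. Since $\MM_b$ is a normal Cartier divisor, $\MM$ is smooth at the codimension one points of $\MM_b$. Adjunction and (2) now give (1).

Finally, Mumford's formula gives $\lambda_d=\lambda_1+\binom d2(12\lambda_1-\delta)$ on $\overline{\sM}_g$, where $\delta$ is the boundary class. The class $a\lambda_1-\delta$ is ample for $a>11$ (see \cite{CH}). Since all $d_i\geq2$, each $\lambda_{d_i}$ is ample.
\end{proof}

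\end{document}
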